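# Local spectral statistics of the Hessian at the global minimum of high-dimensional random landscapes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hessian at the global minimum of an $N$-dimensional isotropic Gaussian landscape confined by a parabola of curvature $\mu>0$. For every $N$, every $\mu$ and every sufficiently smooth covariance, we couple its spectrum to that of a shifted GOE matrix. The eigenvalue displacements are nonnegative and ordered, and their expected sum is bounded independently of $N$. Wigner–Dyson gap statistics in the bulk, and the Tracy–Widom law at the upper edge measured from the mean eigenvalue, follow in all phases. A convex variational problem gives the centre of the spectrum and the limits of the extreme eigenvalues. This proves the replica predictions of Fyodorov and Le Doussal in the glassy regime and extends them to any pattern of replica symmetry breaking. In gapped phases the lowest eigenvalues are also shown to obey the Tracy–Widom law, the only case left open being the glassy phase of the purely exponential covariance.

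## 1. Introduction

### 1.1 Formulation of the problem

The curvature of a random landscape at its deepest point governs the small oscillations of a disordered system about its ground state. The basic model is

$$\mathcal H(u)=\frac\mu2|u|^2+V(u),\qquad u\in\mathbb R^N, \tag{1}$$

where $V$ is a centred Gaussian field with

$$\mathbb E\,(V(u)-V(u'))^2=2N\Big[B(0)-B\Big(\frac{|u-u'|^2}{2N}\Big)\Big],\qquad B(0)-B(q)=\int_{(0,\infty)}(1-e^{-tq})\,\nu(dt). \tag{2}$$

We assume only that $0<\int(t+t^4)\,\nu(dt)<\infty$. This includes smooth short-range, long-range and logarithmic correlations. Put $\sigma=\sqrt{B''(0)}$. The mean number of stationary points is exponentially large precisely when $\mu<\sigma$ [2].

Let $u_*$ be the global minimum and $K=\nabla^2\mathcal H(u_*)$. Write $\lambda_1\le\dots\le\lambda_N$ for the eigenvalues of $K$ and $\bar\lambda=N^{-1}\operatorname{tr}K$.

Fyodorov and Le Doussal [1] found by the replica method that the mean spectral density of $K$ is a semicircle of radius $2\sigma$. They computed its centre in the replica-symmetric phase and in the phases with one-step (1RSB) and full replica symmetry breaking. They also conjectured Wigner–Dyson correlations in the bulk, and Tracy–Widom fluctuations of the lowest eigenvalues in gapped phases.

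Xu and Zeng [4] proved the semicircle law and the convergence of $\lambda_1$ for $\mu>\sigma$. Their method needs the stationary point to be unique, and they left $\mu<\sigma$ open.

Our results cover all $\mu$ and resolve individual eigenvalues. Let $w_1\le\dots\le w_N$ be the eigenvalues of a GOE matrix $G$ with density proportional to $e^{-N\operatorname{tr}G^2/4}$. Constants $c,C$ never depend on $N$.

**Theorem 1.** *For all $N\ge2$ and $\mu>0$, one can realise $K$, $w$ and a real random variable $\zeta$ on one probability space so that*

$$\lambda_i=\zeta+\sigma(w_i+\delta_i),\qquad \delta_1\ge\delta_2\ge\dots\ge\delta_N\ge0,\qquad \mathbb E\sum_{i=1}^N\delta_i\le\frac{2\sigma}{\mu}. \tag{3}$$

*Moreover $\mathbb P(|\zeta-\mathbb E\zeta|\ge t)\le2e^{-Nt^2/2\sigma^2}$, $\ \mathbb E|\zeta-\bar\lambda|\le C/N$, and $\mathbb E\delta_1\le C_\varepsilon N^{-1/2+\varepsilon}$ for every $\varepsilon>0$.*

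To locate the spectrum, consider

$$\mathcal P(\chi)=\int_0^\infty\Big[B''(q)\chi(q)+\frac1{\chi(q)}-\mu\Big]dq \tag{4}$$

on continuous, concave, nondecreasing functions $\chi:[0,\infty)\to[0,1/\mu]$.

**Theorem 2.** *$\mathcal P$ has a unique minimiser $\chi$, and $\chi_0:=\chi(0)\in(0,1/\sigma]$. In probability, the empirical spectral measure of $K$ converges to the semicircle law of radius $2\sigma$ and centre $\mu_{\rm eff}$, while $\lambda_1\to\lambda_-$ and $\lambda_N\to\lambda_+$. Here*

$$\mu_{\rm eff}=\frac1{\chi_0}+\sigma^2\chi_0,\qquad \lambda_\pm=\mu_{\rm eff}\pm2\sigma=\frac{(1\pm\sigma\chi_0)^2}{\chi_0}. \tag{5}$$

Section 2.4 recovers the formulas of [1] from (5), and shows that the 1RSB gap is strictly positive for every $\mu<\sigma$.

**Theorem 3.** *Fix $n\ge1$ and $\mu>0$.*

*(a) Bulk. Let $O:\mathbb R^n\to\mathbb R$ be 1-Lipschitz for the $\ell^1$ norm, and put $O_i(y)=O\big(N(y_{i+1}-y_i),\dots,N(y_{i+n}-y_{i+n-1})\big)$. For $\kappa>0$ and any nonempty set of indices $I\subset[\kappa N,N-n]$,*

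$$\Big|\frac1{|I|}\sum_{i\in I}\big(\mathbb E\,O_i(\lambda/\sigma)-\mathbb E\,O_i(w)\big)\Big|\le\frac{2n\sigma}{\kappa\mu|I|}.$$

*(b) Upper edge. The vector $\sigma^{-1}N^{2/3}(\lambda_{N+1-j}-\bar\lambda-2\sigma)_{j\le n}$ has the same limit law as $N^{2/3}(w_{N+1-j}-2)_{j\le n}$. For $n=1$ this is the GOE Tracy–Widom law.*

*(c) Lower edge. Suppose $\lambda_->0$. If $\mu<\sigma$, suppose also that $\nu$ is not a single atom. Then $\mathbb E\delta_1\le C_\varepsilon N^{-5/6+\varepsilon}$, and $\sigma^{-1}N^{2/3}(\bar\lambda-2\sigma-\lambda_j)_{j\le n}$ has the limit law in (b).*

We centre at $\bar\lambda$ because even the Hessian at a fixed point contains a random multiple of the identity of size $N^{-1/2}\gg N^{-2/3}$.

Two related lines of work should be mentioned. The free energy of models of type (1) was obtained rigorously by Klimovsky [5] and by Ben Arous and Kivimae [6]. For spherical spin glasses, Sellke [8] proved the analogue of (5) for the bulk edges and excluded outliers at the edge nearest zero for even mixtures; see also Xu and Yang [9]. These results are macroscopic. To our knowledge, local Hessian statistics at the global minimum have not been established before in a glassy phase of either family.

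### 1.2 The landscape seen from its global minimum

We may take $V(0)=0$. Let $Z_1,Z_2$ be independent white noises on $(0,\infty)\times\mathbb R^N$ with control measure $\nu(dt)\,\mathcal N(0,\frac tN\mathrm I)(dp)$. We realise $V$ together with an auxiliary stationary field $U$:

$$V(x)=\sqrt N\!\int\big[(\cos p\!\cdot\!x-1)\,dZ_1+\sin p\!\cdot\!x\,dZ_2\big],\qquad U(x)=-\sqrt N\!\int t\,\big[\cos p\!\cdot\!x\,dZ_1+\sin p\!\cdot\!x\,dZ_2\big].$$

Almost surely $V$ is $C^3$ and $V(x)=o(|x|^2)$. With any fixed positive definite quadratic confinement, the minimum therefore exists, and it is almost surely unique (see [4, Section 2] and [17, Lemma 2.6]). Define

$$h(x)=\frac\mu2|x|^2+V(x)-x\cdot\nabla V(0),\qquad J(h)=\det\nabla^2h(0)\;\mathbf 1\{h\ge0\text{ on }\mathbb R^N\}. \tag{6}$$

The next identity is of Kac–Rice type [10]. It uses the Lagrangian map familiar from Burgers turbulence.

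**Lemma 1.** *The formula $d\mathbb Q=\mu^{-N}J(h)\,d\mathbb P$ defines a probability measure. Under $\mathbb Q$, the pair $(h,U(0))$ has the law that $\big(\mathcal H(u_*+\cdot)-\mathcal H(u_*),\,U(u_*)\big)$ has under $\mathbb P$. If $\mu|x|^2$ in (6) is replaced by $x^T\Lambda x$ with $\Lambda\succ0$, then*

$$\mathbb E\,J(h)=\det\Lambda. \tag{7}$$

*Proof.* Put $T(u)=u+\Lambda^{-1}\nabla V(u)$ and $h_u(x)=\frac12x^T\Lambda x+V(u+x)-V(u)-x\cdot\nabla V(u)$. A point $u$ minimises $\frac12(u-y)^T\Lambda(u-y)+V(u)$ if and only if $T(u)=y$ and $h_u\ge0$. In that case $h_u$ is the landscape recentred at $u$.

For a probability density $\varphi$ and a functional $\Psi\ge0$, the area formula gives

$$\int\varphi(y)\sum_{u:\,T(u)=y}\mathbf 1\{h_u\ge0\}\,\Psi(h_u,U(u))\,dy=\int\varphi(T(u))\,\frac{J(h_u)}{\det\Lambda}\,\Psi(h_u,U(u))\,du.$$

Take expectations. On the left, the sum almost surely has one term, whose law does not depend on $y$. On the right, the law of $(\nabla V(u),h_u,U(u))$ does not depend on $u$, and $\int\varphi(u+\Lambda^{-1}\nabla V(0))\,du=1$. Hence the mean of $\Psi$ at the global minimum is $\mathbb E[J(h)\Psi(h,U(0))]/\det\Lambda$. ∎

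We may therefore study $K=\nabla^2h(0)$ under $\mathbb Q$.

## 2. Convexity analysis of the Hessian problem

### 2.1 Main idea

Being the *global* minimum is a convex constraint on the field. On $C^2$ functions vanishing to first order at the origin, $J$ is log-concave, because $\{h\ge0\}$ is a convex set on which $\nabla^2h(0)\succeq0$. It is also nondecreasing in $h$.

The matrix part of $K$ is thus a GOE matrix tilted by an increasing log-concave function. The tilt pushes every eigenvalue upwards, and the lower ones harder. Identity (7) bounds the total force. This gives (3) without any knowledge of the pattern of replica symmetry breaking.

### 2.2 The tilted ensemble

**Lemma 2.** *Let $X>-\infty$ be the infimum of countably many variables that are affine in the noise and have variance at most $L^2$. Then*

$$\mathbb Q\big(\pm(X-\mathbb E_{\mathbb Q}X)\ge t\big)\le e^{-t^2/2L^2},\qquad \mathbb Q(X\ge0)\,\mathbb Q(X\le-t)\le e^{-t^2/8L^2}. \tag{8}$$

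*The first bound also holds for an $L$-Lipschitz function of finitely many standard Gaussian coordinates of the noise. Finally, $\mathbb Q(E)\le e^{CN}\mathbb P(E)^{1/2}$ for every event $E$.*

*Proof.* For a dense sequence $(x_j)$, $J$ is the decreasing limit of

$$J_m=\det K\;\mathbf 1\{K\succeq0,\ h(x_1)\ge0,\dots,h(x_m)\ge0\}.$$

Each $J_m$ is a log-concave function of a finite-dimensional Gaussian vector. A log-concave tilt of a standard Gaussian measure satisfies the Gaussian concentration inequality [16]. Apply this to finite minima and pass to the limit by dominated convergence; $X$ has all moments by the Borell–TIS inequality.

For the second bound, one of $0$ and $-t$ lies at distance at least $t/2$ from the mean, on the relevant side. The last claim follows from Cauchy–Schwarz and $\mathbb E\|\nabla^2h(0)\|^{2N}\le e^{CN}$. ∎

For $a\ge0$ put $\varphi_a(t)=e^{-at}/\sqrt{B''(2a)}$ and

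$$M_a=-\sqrt N\int\varphi_a(t)\Big(pp^T-\frac tN\mathrm I\Big)dZ_1,\qquad \xi_a=-\frac1{\sqrt N}\int t\,\varphi_a(t)\,dZ_1,\qquad f_a(q)=\frac{B''(q+a)}{\sqrt{B''(2a)}}.$$

Values $a>0$ are needed only for Theorem 3(c). Under $\mathbb P$, $M_a$ is a GOE matrix and $\xi_a$ is an independent $\mathcal N(0,1/N)$ variable. Also

$$K=\zeta\,\mathrm I+\sigma M_0,\qquad \zeta:=\mu+\sigma\xi_0=\mu+U(0)/N. \tag{9}$$

Write $q=|x|^2/2N$. Integration over $p$ gives $\operatorname{Cov}((M_a)_{ij},h(x))=f_a(q)x_ix_j/N$ and $\operatorname{Cov}(\xi_a,h(x))=\int_0^qf_a$. By Gaussian regression,

$$h(x)=\frac\mu2|x|^2+\frac12f_a(q)\,x^TM_ax+N\xi_a\int_0^qf_a+r_a(x), \tag{10}$$

where $r_a$ is independent of $(M_a,\xi_a)$ and has a rotation-invariant law. The function $f_a$ is positive and decreasing, and $f_a(0)\le\sigma$ by Cauchy–Schwarz. Therefore

$$0\le\frac12f_a(q)|x|^2\le N\int_0^qf_a\le\frac\sigma2|x|^2. \tag{11}$$

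Let $F_a(M)=\mu^{-N}\mathbb E[J(h)\mid M_a=M]$, defined for every $M$ through (10). It is the density of $M_a$ under $\mathbb Q$ with respect to the GOE.

**Lemma 3.** *$F_a$ is positive, orthogonally invariant, log-concave, and nondecreasing for the order $\preceq$. Wherever it is differentiable,*

$$\operatorname{tr}\nabla\log F_a(M)\le N\,\mathbb E_{\mathbb Q}[\xi_a\mid M_a=M]. \tag{12}$$

*Furthermore $0\le\mathbb E_{\mathbb Q}\xi_a\le\sigma/\mu$ and $\mathbb E_{\mathbb Q}\operatorname{tr}M_a\le2\sigma/\mu$.*

*Proof.* Invariance and monotonicity follow from (10). Log-concavity follows from Prékopa's theorem applied to $J_m$.

Let $s>0$. By (11), the shift $M_a\to M_a+s\mathrm I$ raises $h$ by no more than $\xi_a\to\xi_a+s$. The latter raises it by no more than $\mu\to\mu+\sigma s$. The first comparison and a Gaussian change of variable give

$$F_a(M+s\mathrm I)\le\mu^{-N}\mathbb E\big[J(h)\,e^{Ns\xi_a-Ns^2/2}\,\big|\,M_a=M\big].$$

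Since $F_a$ is monotone and not identically zero, the left side is positive for large $s$. Hence $F_a(M)>0$. Differentiation at $s=0$ gives (12).

The comparison with $\mu+\sigma s$, together with (7), shows that

$$\mathbb E_{\mathbb Q}\,e^{Ns\xi_a-Ns^2/2}\quad\text{and}\quad\mathbb E_{\mathbb Q}\,e^{Ns\operatorname{tr}M_a/2-N^2s^2/4}$$

are both at most $(1+\sigma s/\mu)^N$. Apply Jensen's inequality and let $s\downarrow0$. Finally, $\mathbb E_{\mathbb Q}\xi_a\ge0$ because $J$ is nondecreasing in $\xi_a$. ∎

### 2.3 Monotone coupling and GOE statistics

Let $p_0(y)\propto\prod_{i<j}(y_j-y_i)\,e^{-N|y|^2/4}$ be the GOE eigenvalue density on $\{y_1<\dots<y_N\}$.

The next proof drives two Dyson Brownian motions with the same noise, as in [11]. That this coupling preserves an ordering of the gaps appears in [12, 13]. We need a version with an additional force.

**Lemma 4.** *Let $F:\mathbb R^N\to(0,\infty)$ be symmetric, log-concave and nondecreasing in each variable. There is a coupling of $w\sim p_0$ and $y$ with density proportional to $Fp_0$ such that $\delta=y-w$ satisfies $\delta_1\ge\dots\ge\delta_N\ge0$.*

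*Proof.* Suppose first that $g=\nabla\log F$ is bounded and Lipschitz. Symmetry, concavity and monotonicity give $g_1\ge\dots\ge g_N\ge0$ at ordered points. Consider

$$dy_i=\sqrt2\,db_i+\Big(\sum_{j\ne i}\frac1{y_i-y_j}-\frac N2y_i+g_i(y)\Big)dt.$$

Let $w$ solve the same equation without $g$, with the same Brownian motions and the same starting point. The particles $w_i$ never collide [15, Section 4.3], and by Girsanov's theorem neither do the $y_i$. Subtracting the equations gives

$$\dot\delta_i=\sum_{j\ne i}c_{ij}(\delta_j-\delta_i)-\frac N2\delta_i+g_i,\qquad c_{ij}=\frac1{(y_i-y_j)(w_i-w_j)}>0.$$

Put $d_i=\delta_i-\delta_{i+1}$ for $i<N$, and $d_N=\delta_N$. With coefficients $\alpha_i$ continuous in time,

$$\dot d_i=-\alpha_id_i+\sum_{j<i}(c_{ij}-c_{i+1,j})(\delta_j-\delta_i)+\sum_{j>i+1}(c_{i+1,j}-c_{ij})(\delta_{i+1}-\delta_j)+g_i-g_{i+1},$$

$$\dot d_N=-\frac N2d_N+\sum_{j<N}c_{Nj}(\delta_j-\delta_N)+g_N.$$

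Both configurations are ordered, so the differences of $c$'s are nonnegative. Each difference of $\delta$'s is a sum of $d$'s. Thus $d$ solves a linear system with nonnegative off-diagonal coefficients, a nonnegative source and $d(0)=0$. It follows that $d\ge0$ at all times.

Both diffusions are reversible and irreducible, so their laws converge to the required marginals. Any subsequential limit of the joint law is the desired coupling.

For general $F$, replace $\log F(y)$ by $\sup_z[\log F(y+z)-m|z|]$ and convolve with a Gaussian of width $m^{-2}$. This preserves the hypotheses and makes the gradient bounded and Lipschitz. The approximations converge to $\log F$ and, for large $m$, have a common affine upper bound. The densities therefore converge in total variation, and we again take a limit of couplings. ∎

Apply Lemma 4 to $F_0$ restricted to diagonal matrices, so that $y$ is the spectrum of $M_0$ under $\mathbb Q$. By (9) and Lemma 3 we obtain (3), since $\mathbb E\sum\delta_i=\mathbb E_{\mathbb Q}\operatorname{tr}M_0$. Lemma 2 gives the concentration of $\zeta$. The identity $\bar\lambda-\zeta=\sigma N^{-1}\sum(w_i+\delta_i)$ gives $\mathbb E|\zeta-\bar\lambda|\le C/N$. Since the $\delta_i$ are ordered,

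$$\mathbb E\,\delta_k\le\frac{2\sigma}{\mu k}. \tag{13}$$

*Proof of Theorem 3(a) and (b).* The $i$-th gaps of $w$ and $\lambda/\sigma$ differ by $\delta_i-\delta_{i+1}\ge0$. These differences telescope, so

$$\sum_{i\in I}|O_i(\lambda/\sigma)-O_i(w)|\le nN\delta_{\lceil\kappa N\rceil}.$$

Now (a) follows from (13). For (b), both $\delta_{N+1-j}$ and $|\zeta-\bar\lambda|$ have mean $O(1/N)$. ∎

The lower edge is controlled by the force on the lowest $k$ eigenvalues,

$$S_k=\sum_{i\le k}\partial_i\log F_0(y).$$

**Lemma 5.** *For $\varepsilon>0$, $N$ large and $1\le k\le N/3$,*

$$\mathbb E(\delta_k-\delta_{2k})\le N^\varepsilon\min\big\{(k/N)^{2/3},\;N^{-4/3}k^{-2/3}\,\mathbb E S_k\big\}+N^{-2}. \tag{14}$$

*Proof.* The densities $F_0p_0$ and $p_0$ are locally Lipschitz and vanish when two coordinates meet. Their derivatives are integrable, by (12) and the polynomial growth of $F_0$. Integrate $\sum_{i\le k}\partial_i$ of each density and subtract:

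$$\mathbb ES_k=\frac N2\,\mathbb E\sum_{i\le k}\delta_i+\mathbb E\sum_{i\le k<j}\Big[\frac1{y_j-y_i}-\frac1{w_j-w_i}\Big].$$

Each bracket is at least $(\delta_i-\delta_j)/(w_j-w_i)^2\ge0$. Keeping only $2k<j\le3k$ gives

$$\mathbb ES_k\ge k^2\,\mathbb E\,\frac{\delta_k-\delta_{2k}}{(w_{3k}-w_1)^2}.$$

Also $\delta_k-\delta_{2k}\le w_{3k}-w_1$, because $y$ is ordered. By GOE rigidity [14], $w_{3k}-w_1\le N^{\varepsilon/2}(k/N)^{2/3}$ outside an event of probability at most $N^{-10}$. That event contributes less than $N^{-2}$, by Cauchy–Schwarz. ∎

Lemma 3 gives $\mathbb ES_k\le N\sigma/\mu$. The minimum in (14) is at most the geometric mean of its two entries, which is $O(N^{-1/2})$. Sum over $k=1,2,4,\dots$ up to $N^{5/6}$ and use (13) for the remainder. This gives $\mathbb E\delta_1\le C_\varepsilon N^{-1/2+\varepsilon}$ and completes the proof of Theorem 1.

### 2.4 Solution of the variational problem and the centre of the semicircle

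The integrand in (4) is nonnegative and strictly convex in $\chi$, and $\mathcal P(1/\mu)<\infty$. Helly's theorem and Fatou's lemma give a minimiser $\chi$, which is unique. Finiteness of $\mathcal P$ forces $\chi(\infty)=1/\mu$.

Suppose $\chi_0=0$, and take $b>0$ with $\chi(b)<1/\sigma$. The integrand is strictly decreasing in $\chi$ below $1/\sigma$. Replacing $\chi$ on $[0,b]$ by its left tangent at $b$ would therefore lower $\mathcal P$, unless $\chi$ is already linear there. But then $\int1/\chi$ diverges. Hence $\chi_0>0$.

Write $\chi(q)=1/\mu-\int(s-q)_+\,\mathfrak m(ds)$, with $\mathfrak m=-\chi''$ a measure on $(0,\infty)$. Put

$$\Phi(s)=\int_0^s(s-q)\big[\chi(q)^{-2}-B''(q)\big]dq.$$

The variation $\mathfrak m\to\mathfrak m+\varepsilon\cdot(\text{unit mass at }s)$ gives $\Phi(s)\ge0$. The variation $\mathfrak m\to(1-\varepsilon)\mathfrak m$ gives $\int\Phi\,d\mathfrak m\le0$. Therefore

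$$\Phi\ge0,\qquad \Phi=\Phi'=0\ \text{ on }\{0\}\cup\operatorname{supp}\mathfrak m. \tag{15}$$

In particular $\Phi''(0)\ge0$, which says $\chi_0\le1/\sigma$. The support of $\mathfrak m$ is bounded, because $\Phi''(s)\to\mu^2$.

Appendix A deduces from the spherical ground state formula [7] that

$$\lim_{N\to\infty}N^{-1}\,\mathbb E\min\mathcal H=-\tfrac12\min\mathcal P, \tag{16}$$

assuming only $\int(t+t^2)\,d\nu<\infty$. As in [7, 8], we extract an observable by perturbing this formula.

*Proof of Theorem 2.* The field $V+\varepsilon(U-U(0))$ is of the form (2), with measure $(1-\varepsilon t)^2\nu(dt)$. This replaces $B''$ by $B''+2\varepsilon B'''+\varepsilon^2B''''$. Use $u_*$ as a trial point for the perturbed landscape, and $\chi$ as a trial function for the perturbed functional. Then (16), (9) and Lemma 1 give

$$\liminf_{N\to\infty}\ \varepsilon\,(\mathbb E\zeta-\mu)\ge-\varepsilon\int_0^\infty B'''\chi\,dq-C\varepsilon^2$$

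for both signs of $\varepsilon$. Letting $\varepsilon\to0$,

$$\lim_{N\to\infty}\mathbb E\zeta=\mu-\int_0^\infty B'''\chi\,dq=\mu+\sigma^2\chi_0+\int_0^\infty B''\chi'\,dq.$$

Since $\chi'(q)=\mathfrak m((q,\infty))$, (15) gives $\int(\chi^{-2}-B'')\chi'\,dq=\int\Phi'\,d\mathfrak m=0$. Thus $\int B''\chi'\,dq=1/\chi_0-\mu$, and $\mathbb E\zeta\to\mu_{\rm eff}$. Theorem 1 now transfers the semicircle law and the limits $w_1\to-2$, $w_N\to2$ to $K$. ∎

The cases treated in [1] are distinguished by the function of Fyodorov and Sommers [3],

$$A=\tfrac32(B''')^2-B''B''''=2(B'')^{5/2}\big[(B'')^{-1/2}\big]''.$$

#### 2.4.1 Replica-symmetric phase

For $\mu\ge\sigma$, the constant $\chi=1/\mu$ minimises the integrand pointwise. Hence $\lambda_-=(\mu-\sigma)^2/\mu$.

#### 2.4.2 One-step replica symmetry breaking

Let $\mu<\sigma$ and $A>0$ everywhere. Then $\mathfrak m\neq0$, because $\chi_0\le1/\sigma$. The function $\chi-(B'')^{-1/2}$ is strictly concave, so $\Phi''$ has at most two zeros in $[0,\infty)$.

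By Rolle's theorem, $\Phi''$ has two zeros strictly between any two double zeros of $\Phi$. So (15) forces $\mathfrak m$ to be a single atom, of mass $v$ at a point $\mathcal Q$, and also forces $\Phi''(0)\ne0$. Therefore

$$\chi_0=1/\mu-v\mathcal Q<1/\sigma,$$

and $\lambda_->0$ for every $\mu<\sigma$. The conditions $\Phi'(\mathcal Q)=\Phi(\mathcal Q)=0$ become

$$\frac{\mu^2\mathcal Q}{1-\mu v\mathcal Q}=B'(\mathcal Q)-B'(0),\qquad \frac{\ln(1-\mu v\mathcal Q)}v=-\mu\mathcal Q+v\big[B(\mathcal Q)-B(0)-\mathcal QB'(\mathcal Q)\big].$$

These are the replica equations of [1], and (5) is the lower edge predicted there.

#### 2.4.3 Full replica symmetry breaking and logarithmic correlations

Let $\mu<\sigma$ and $A\le0$ everywhere. The logarithmic covariance has $A\equiv0$. The pointwise minimiser $\min\{(B'')^{-1/2},1/\mu\}$ is concave, so it equals $\chi$. Thus $\chi_0=1/\sigma$ and $\lambda_-=0$.

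For $\mu$ just below $\sigma$, this argument needs only $A(0)<0$. A short-range potential can therefore be gapless. An example is $B(q)=9e^{-q}+e^{-10q}/100$, for which $A(0)=\frac32\cdot19^2-10\cdot109<0$.

### 2.5 The lower edge in gapped phases

To prove Theorem 3(c) we must improve the bound $\mathbb ES_k\le CN$. We show that the lowest $k$ eigenvalues can be pulled a fixed distance below the edge at little cost in $F_0$. By concavity, the force on them is then small.

Throughout, $N$ is large, $\Pi$ is an orthogonal projection of rank $1\le k\le N^{5/6}$, and constants do not depend on $k$. Let $\rho_{\rm sc}$ be the semicircle law on $[-2,2]$, for which $\int(x+2)^{-1}d\rho_{\rm sc}=1$. Given $\theta'<1$, take any $\tau>0$ with $\int(x+2+2\tau)^{-1}d\rho_{\rm sc}>\theta'$, and define

$$\mathcal G(\theta',\tau)=\big\{Y:\ \lambda_{\min}(Y)\ge-2-\tau,\ \ N^{-1}\operatorname{tr}(Y+2+2\tau)^{-1}\ge\theta'\big\}.$$

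The following lemma, proved in Appendix B, concerns perturbations too weak to create outliers. It holds in every phase.

**Lemma 6.** *Fix $a\ge0$ and $0<\theta<1$.*

*(i) $\mathbb Q\big(M_a-s\Pi\notin\mathcal G(\theta',\tau)\big)\le e^{-cN}$, uniformly in $s\in[0,1]$.*

*(ii) $\mathbb Q\big(h(x)\ge\frac\theta2f_a(q)\,x^T\Pi x\text{ for all }x\big)\ge e^{-Ck}$.*

In a gapped phase we can go beyond the outlier threshold $s=1$ for $M_0$.

**Lemma 7.** *Under the hypotheses of Theorem 3(c), there is $s>1$ such that*

$$X_\Pi=\inf_{x\ne0}\frac{2h(x)-s\,f_0(q)\,x^T\Pi x}{|x|^2}$$

*satisfies $\mathbb Q(X_\Pi<-\eta)\le N^{-2}$, where $\eta=\sqrt{k/N}\,\log N$.*

*Proof.* By Taylor's formula, $2h(x)/|x|^2-\mu$ is an average of second directional derivatives of $V$. Its variance is therefore at most $3\sigma^2/N$.

Suppose that the infimum over some region is nonnegative with $\mathbb Q$-probability at least $e^{-Ck}$. By (8), it is below $-\eta$ with probability at most $e^{Ck-ck\log^2N}$. It suffices to cover $\mathbb R^N\setminus\{0\}$ by at most two such regions.

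If $\mu>\sigma$, choose $1<s<\mu/\sigma$. Since $f_0\le\sigma$, monotonicity of $J$ and (7) give

$$\mathbb Q(X_\Pi\ge0)\ge\mu^{-N}\,\mathbb E\,J\big(h-\tfrac{s\sigma}2x^T\Pi x\big)=(1-s\sigma/\mu)^k.$$

Otherwise $\nu$ is not a single atom, and we split at $q=\rho$ for a small $\rho>0$.

*The region $q\le\rho$.* For unit vectors $e$, let $D(x,e)=e^T(\nabla^2V(x)-\nabla^2V(0))e$. Third directional derivatives of $V$ have variance at most $15|B'''(0)|/N^2$. Hence $\operatorname{Var}D\le C\rho/N$ and

$$\mathbb E\big(D(x,e)-D(x',e')\big)^2\le C|x-x'|^2/N^2+C\rho\,|e-e'|^2/N.$$

The Sudakov–Fernique inequality gives $\mathbb E\sup|D|\le C\sqrt\rho$. For small $\rho$, Borell–TIS then gives $\mathbb P(\sup|D|>\lambda_-/2)\le2e^{-cN/\rho}$, with $c$ independent of $\rho$. By the last claim of Lemma 2, we can fix $\rho$ so small that this event also has $\mathbb Q$-probability $o(1)$.

Let $s\le1+\lambda_-/4\sigma$. We know that $\zeta\to\lambda_-+2\sigma$. By (9) and Lemma 6(i) with small $\tau$, we have $K-s\sigma\Pi\succeq\lambda_-/2$ with $\mathbb Q$-probability $1-o(1)$. With probability $1-o(1)$, therefore,

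$$2h(x)\ge x^TKx-\tfrac12\lambda_-|x|^2\ge s\sigma\,x^T\Pi x\ge sf_0(q)\,x^T\Pi x\qquad(q\le\rho).$$

*The region $q\ge\rho$.* Since $B''$ is log-convex, $f_\rho/f_0$ is nondecreasing. Since $\nu$ is not a single atom, Cauchy–Schwarz is strict in

$$\frac{f_\rho(\rho)}{f_0(\rho)}=\frac{\sqrt{B''(0)B''(2\rho)}}{B''(\rho)}>1.$$

Take $s>1$ also below this ratio. Then $sf_0\le\theta f_\rho$ on $[\rho,\infty)$ for some $\theta<1$, and Lemma 6(ii) with $a=\rho$ applies. ∎

**Lemma 8.** *Under the same hypotheses, $\mathbb ES_k\le C\sqrt{Nk}\,\log N$.*

*Proof.* For real $b$, let

$$F(b,M)=\mu^{-N}\,\mathbb E\big[J\big(h+\tfrac b2|x|^2\big)\,\big|\,M_0=M\big].$$

As in Lemma 3, this function is jointly log-concave, invariant, monotone, and positive for $b>-\mu$. By (7), its GOE average is $(1+b/\mu)^N$. Let $\Gamma(M)\ge0$ be the right derivative of $\log F$ in $b$ at $0$. Fatou's lemma gives $\mathbb E_{\mathbb Q}\Gamma\le N/\mu$.

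Take $s$ and $\eta$ from Lemma 7. On $\{X_\Pi\ge-\eta\}$, the function

$$h'=h+\eta|x|^2-\tfrac s2f_0(q)\,x^T\Pi x$$

is at least $\eta|x|^2/2$. Its Hessian at the origin satisfies $K'\succeq\eta$, so

$$\det K\le\det(K'+s\sigma\Pi)\le(1+s\sigma/\eta)^k\det K'\le N^k\det K'.$$

By (10), it follows that

$$F(2\eta,M-s\Pi)\ge N^{-k}\,F(0,M)\;\mathbb Q(X_\Pi\ge-\eta\mid M_0=M). \tag{17}$$

Fix $\theta'\in(1/s,1)$ and a corresponding $\tau$. Let $\Pi$ now be uniformly random and independent of the field. Call $M$ *good* if $M\in\mathcal G(\theta',\tau)$ and the $\Pi$-average of $\mathbb Q(X_\Pi<-\eta\mid M_0=M)$ is at most $1/4$. By Lemmas 6 and 7, $M_0$ is good with probability $1-O(N^{-2})$.

Fix a good $M$ with spectrum $y$, and put $R=(M+2+2\tau)^{-1}$, so that $\|R\|\le1/\tau$. Consider two properties of $\Pi$.

- The conditional probability in (17) is at least $1/2$. By Markov's inequality, this holds with probability at least $1/2$.
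- Every unit vector $e$ in the range of $\Pi$ has $e^TRe>1/s$. This holds with probability $1-o(1)$, by concentration on the sphere and a net of size $9^k$.

Choose $\Pi$ with both properties. For $x=Re$ we have $|\Pi x|\ge e^TRe$, and so

$$x^T(R^{-1}-s\Pi)x\le e^TRe-s\,(e^TRe)^2<0.$$

Thus $M-s\Pi$ has $k$ eigenvalues below $-2-2\tau\le y_1-\tau$. Its ordered spectrum is therefore coordinatewise at most $y-\tau\mathbf 1_k$, where $\mathbf 1_k$ is the indicator of the first $k$ coordinates.

Now (17), monotonicity and concavity give, for almost every good $M$,

$$-k\log N-\log2\le\log F(2\eta,y-\tau\mathbf 1_k)-\log F(0,y)\le2\eta\,\Gamma(M)-\tau S_k.$$

Good matrices thus contribute at most $C(N\eta+k\log N)\le C\sqrt{Nk}\log N$ to $\mathbb ES_k$. By (12), Cauchy–Schwarz and $\mathbb E_{\mathbb Q}\xi_0^2\le C$, the others contribute $O(1)$. ∎

*Proof of Theorem 3(c).* Lemmas 5 and 8 give

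$$\mathbb E(\delta_k-\delta_{2k})\le N^{-5/6+2\varepsilon}k^{-1/6}\qquad(k\le N^{5/6}).$$

Sum over powers of two and use (13) for the remainder. This yields $\mathbb E\delta_1\le C_\varepsilon N^{-5/6+\varepsilon}$ for every $\varepsilon>0$, which is $o(N^{-2/3})$. The limit law follows from (3), the bound on $\zeta-\bar\lambda$, and the symmetry $G\to-G$. ∎

## 3. Conclusions and discussion

Selecting the deepest of exponentially many stationary points shifts the Hessian by a macroscopic multiple of the identity, given by (5). Apart from that shift, it moves the GOE eigenvalues by a total amount of order one. Replica symmetry breaking therefore determines the position of the spectrum but does not affect the statistics of the bulk gaps or of the upper edge. In the gapped phases covered by Theorem 3(c), the same is true of the lower edge.

Three questions remain open.

- For $B(q)=Ce^{-tq}$ and $\mu<\sigma$, all the matrices $M_a$ coincide and the proof of Lemma 7 does not apply. All our other results hold in this case, including $\lambda_1\to\lambda_->0$.
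- In gapless phases we locate $\lambda_1-\bar\lambda$ to precision $N^{-1/2+\varepsilon}$ but do not find its limit law.
- We bound the fluctuations of $\bar\lambda$ by $O(N^{-1/2})$ without identifying their law.

## Appendix A. The ground state energy

We prove (16) by restriction to spheres, a reduction used at positive temperature in [5, 6].

Consider a centred Gaussian field on $\{|x|^2=N\}$ with covariance $N\Xi(x\cdot x'/N)$, where $\Xi(z)=\sum_{p\ge1}\gamma_p^2z^p$. Theorem 1 of Chen and Sen [7] says that its expected maximum, divided by $N$, converges to

$$\frac12\inf_\psi\Big[\Xi'(0)\psi(0)+\int_0^1\Big(\Xi''\psi+\frac1\psi\Big)dz\Big]. \tag{18}$$

The infimum is over positive, continuous, concave, nonincreasing $\psi$ on $[0,1]$.

The theorem is stated for a deterministic linear term and rapidly decaying $\gamma_p$. A Gaussian linear term is equivalent, by rotation invariance. When $\Xi'(0)>0$, truncation extends it to every $\Xi$ with $\Xi'(1)<\infty$. Indeed, let $\epsilon$ be the contribution of the discarded terms to $\Xi'(1)$. The normalised expected maximum changes by at most $\sqrt\epsilon$, by Sudakov–Fernique. The bracket in (18) changes by at most $\epsilon\psi(0)$, and $\psi(0)$ is bounded for near-minimisers.

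On $\{|u|^2=Nr\}$, the increments of $V$ are those of the model $\Xi(z)=B(r-rz)-B(r)$. Substitute $q=r(1-z)$ and $\tilde\chi(q)=r\psi(z)$. The normalised minimum of $\mathcal H$ on this sphere then converges to $-\frac12\inf\mathcal P_r$, where

$$\mathcal P_r(\tilde\chi)=\int_0^\infty B''(q)\,\tilde\chi(q\wedge r)\,dq+\int_0^r\Big(\frac1{\tilde\chi}-\mu\Big)dq.$$

Here $\tilde\chi$ is positive, continuous, concave and nondecreasing on $[0,r]$, with no upper bound.

The limit in $N$ commutes with minimisation over $r$, for three reasons.

- Each normalised spherical minimum has variance $O(r/N)$.
- Sudakov–Fernique gives $\mathbb E\sup_{|u|^2\le Nr}|\nabla V|\le C(1+\sqrt r)\sqrt N$. This gives equicontinuity in $\sqrt r$ on bounded intervals.
- It also gives $\mathbb E\sup_{|u|^2\le Nr}|V|\le CN\sqrt r$. With Borell–TIS on dyadic shells, this makes large $r$ negligible.

Hence $N^{-1}\mathbb E\min\mathcal H\to-\frac12\sup_r\inf\mathcal P_r$.

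Let $\chi$ be the minimiser of $\mathcal P$. For every $r$, $\inf\mathcal P_r\le\mathcal P_r(\chi)\le\mathcal P(\chi)$.

For the converse, let $\mathcal Q=\max(\{0\}\cup\operatorname{supp}\mathfrak m)$. By (15), $\int_0^{\mathcal Q}\chi^{-2}=\int_0^{\mathcal Q}B''$. So there is $r>\mathcal Q$ with $\int_0^r\chi^{-2}=\int_0^\infty B''$. Write any competitor as $\tilde\chi(q\wedge r)=c-\int_{(0,r]}(s-q)_+\,\tilde{\mathfrak m}(ds)$. Convexity and (15) give

$$\mathcal P_r(\tilde\chi)-\mathcal P_r(\chi)\ge\Big(c-\frac1\mu\Big)\Big(\int_0^\infty B''-\int_0^r\chi^{-2}\Big)+\int\Phi\,d(\tilde{\mathfrak m}-\mathfrak m)=\int\Phi\,d\tilde{\mathfrak m}\ge0.$$

For this $r$ we have $\mathcal P_r(\chi)=\mathcal P(\chi)$, and (16) follows. ∎

## Appendix B. Perturbations below the outlier threshold

*Proof of Lemma 6(i).* Apply Lemma 4 to $F_a$, and give the two spectra the same Haar eigenvectors. This couples $M_a$ under $\mathbb Q$ with a GOE matrix $G$ so that $M_a\succeq G$ and $\mathbb E\operatorname{tr}(M_a-G)\le C$.

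Let $\gamma$ be a standard Gaussian vector. For $s\le1$, Sudakov–Fernique gives

$$\mathbb E\max_{|e|=1}\big(-e^TGe+s|\Pi e|^2\big)\le\mathbb E\max_{|e|=1}\Big(\frac{2\gamma\cdot e}{\sqrt N}+|\Pi e|^2\Big)\le\max_{0\le z\le1}\big(2\sqrt{1-z}+z\big)+o(1)=2+o(1).$$

Gaussian concentration now gives the first condition defining $\mathcal G$, with probability $1-e^{-cN}$.

For the second, put $\phi(x)=1/\max(x+2+2\tau,\tau)$. The mean of $N^{-1}\operatorname{tr}\phi(M_a)$ tends to $\int\phi\,d\rho_{\rm sc}>\theta'$ by the coupling, and this quantity concentrates by Lemma 2. By interlacing, a perturbation of rank $k$ changes it by at most $k/N\tau$. ∎

*Proof of Lemma 6(ii).* Let $G$ be a GOE matrix, and put $z(s)=\mathbb EF_a(G-s\Pi)$ for $0\le s\le\theta$. Then $z(0)=1$. By (10) and monotonicity of $J$, the probability in (ii) is at least $z(\theta)$.

By invariance we may take $\Pi=\sum_{l\le k}v_lv_l^T$, for a uniformly random orthonormal frame independent of $G$. With $Y=G-s\Pi$,

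$$-z'(s)=\mathbb E\operatorname{tr}\big(\Pi\,\nabla F_a(Y)\big),\qquad \nabla F_a\succeq0. \tag{19}$$

Fix $\theta'\in(\theta,1)$ and $\mathcal G=\mathcal G(\theta',\tau)$. We claim that

$$\mathbb E[\Pi\mid Y]\preceq\frac{Ck}N\,\mathrm I\qquad\text{for }Y\in\mathcal G. \tag{20}$$

Condition on $Y$ and $v_2,\dots,v_k$. Then $v_1$ has density proportional to $e^{-Ns\,v_1^TYv_1/2}$ on the unit sphere of their orthogonal complement. Let $x_1\le x_2\le\dots$ be the eigenvalues of the compression of $Y$ to that subspace. Let $e_j$ be the coordinates of $v_1$ in the corresponding eigenbasis, and let $\langle\cdot\rangle$ denote the conditional mean.

By sign symmetry, $\langle e_ie_j\rangle=0$ for $i\ne j$. Integration by parts along rotations of the $(1,j)$ plane gives

$$\langle e_1^2\rangle-\langle e_j^2\rangle=Ns\,(x_j-x_1)\,\langle e_1^2e_j^2\rangle.$$

So $\langle e_1^2\rangle$ is the largest second moment. Divide by $N(x_j-x_1+\tau)$ and sum over $j$:

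$$\langle e_1^2\rangle\,\frac1N\sum_j\frac1{x_j-x_1+\tau}\le\frac1{N\tau}+s\,\langle e_1^2\rangle.$$

For $Y\in\mathcal G$, interlacing shows that the coefficient on the left is at least $\theta'-k/N\tau$. Since $s\le\theta<\theta'$, we get $\langle e_1^2\rangle\le C/N$. Summing over the frame proves (20).

Put $C_1=1+\sigma/\mu$ and

$$\tilde F(Y)=\mu^{-N}\,\mathbb E\big[J(h)\,\xi_a\mathbf 1\{\xi_a>C_1\}\,\big|\,M_a=Y\big].$$

By (12), $\operatorname{tr}\nabla F_a\le N(C_1F_a+\tilde F)$. Lemmas 2 and 3 give $\mathbb E\tilde F(G)\le e^{-cN}$. Both $F_a$ and $\tilde F$ are nondecreasing, and $Y\preceq G$. In (19), use (20) on $\mathcal G$ and $\Pi\preceq\mathrm I$ elsewhere:

$$-z'(s)\le Ck\,z(s)+NC_1\,\mathbb E\big[F_a(G)\,\mathbf 1\{G-s\Pi\notin\mathcal G\}\big]+N\,\mathbb E\tilde F(G).$$

The middle expectation is the probability bounded in (i). Hence $-z'\le Ckz+e^{-cN}$, which gives $z(\theta)\ge e^{-Ck}-e^{-cN}$. Since $k=o(N)$, this proves (ii). ∎
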